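\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\J}{\mathbf{J}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}

\title{Classical forms of partial weight one in ordinary families}
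\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a totally real field and $p$ an odd prime unramified in $F$. We prove that a nearly ordinary $p$-adic family of Hilbert modular forms contains a Zariski dense set of classical forms of a given partial weight one exactly when it has complex multiplication. There is no hypothesis on the residual representation, and $p$ may be inert. For $F$ quadratic and $p$ inert, we also show that nearly ordinary forms of weight $(k,1)$ and fixed tame level have complex multiplication once $k$ is large. The main new ingredient is local: an Iwasawa cohomology class whose Sen operator at one embedding vanishes at a Zariski dense set of finite order twists is torsion.
\end{abstract}

\tableofcontents

\section{Introduction}

Ghate and Vatsal \cite{GV} proved that an ordinary family of modular forms with infinitely many classical members of weight one has complex multiplication (CM). This article proves the analogue for Hilbert modular forms of partial weight one, over every totally real field and at every odd unramified prime.

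To state the result, fix a totally real field $F$ of degree $d\ge2$, an odd prime $p$ unramified in $F$, an ideal $\n$ prime to $p$, and a totally odd character $\psi$ of $G_F$ of finite order. Let $\Sigma$ be the set of embeddings $F\to\Qb_p$. A \emph{weight} is a tuple $k=(k_\sigma)_{\sigma\in\Sigma}$ of odd positive integers. It is \emph{regular} if all $k_\sigma\ge3$, and of \emph{partial weight one} otherwise. Put
\[
U=\prod_{\q\mid p}U_\q,\qquad U_\q=1+p\OO_{F_\q},\qquad \Lambda=\OO[[U]],
\]
where $\OO$ is the ring of integers of a large finite extension of $\Q_p$.

Let $\HH$ be Hida's nearly ordinary cuspidal Hecke algebra of tame level $\n$ and determinant $\psi$. Since $p$ is odd, fixing the determinant only removes the twists. A \emph{family} is a $\Lambda$-algebra map from $\HH$ to a normal domain $\I\supset\Lambda$ finite over $\Lambda$, for instance the normalization of a component of $\HH$. A point $x:\I\to\Qb_p$ has \emph{weight $k$} if $x|_U=\varepsilon_x\prod_\sigma\sigma^{k_\sigma-1}$ with $\varepsilon_x$ of finite order. It is \emph{classical} if it is the eigensystem of a classical cusp form of that weight. A family or form \emph{has CM} if its Galois representation is induced from a totally imaginary quadratic extension of $F$.

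\begin{theorem}\label{main}
Let $k$ be any partial weight one. The classical points of weight $k$ are Zariski dense in a family $\I$ if and only if $\I$ has CM.
\end{theorem}

In several cases the weight may also vary.

\begin{theorem}\label{vary}
Let $Z$ be a Zariski dense set of classical points of $\I$, each of partial weight one. Then $\I$ has CM in each of the following cases:
\begin{enumerate}
\item[(i)] the characters $\varepsilon_x$, for $x\in Z$, are Zariski dense in $\operatorname{Spec}\Lambda$;
\item[(ii)] $p$ splits completely in $F$;
\item[(iii)] $F$ is quadratic.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{bounded}
Let $F$ be quadratic and $p$ inert. There is a constant $k_0=k_0(F,p,\n)$ such that every nearly $p$-ordinary cuspidal eigenform of weight $(k,1)$ with $k>k_0$, of level $\n p^r$ for any $r$, and of any character, has CM.
\end{theorem}

Parallel weight one is treated in \cite{BGV}. That work and \cite{GV} rest on the finiteness of the Galois image, which fails in all other weights. Stubley \cite{St} reproved the theorem over $\Q$ by means of Hecke fields. He proposed a route to Theorem~\ref{vary}(ii), conditional on a theory of partially ordinary families and on a classicality theorem. This route needs a prime $\p\mid p$ all of whose embeddings have weight one, so that Galois conjugation preserves $\p$-ordinarity. For inert $p$ and non-parallel weight there is no such prime. That mixed case is the main subject of this article.

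\subsection{Overview of the strategy}

Suppose that $k_\tau=1$, and let $\p$ be the prime induced by $\tau$. At $\p$ the representation of the family is an extension of two characters, with class $c$. At a classical point its Sen operator at $\tau$ vanishes. This is one linear condition on a space of dimension $f=[F_\p:\Q_p]$, so for $f>1$ it does not force the extension to split at that point.

We show that $c$ nevertheless vanishes (Theorem~\ref{local}). Theorems on universal norms, such as those of \cite{Ber,SS}, concern classes that are de Rham at \emph{all} finite order twists. A Zariski dense set of twists can be arbitrarily sparse. Our proof has three steps.
\begin{enumerate}
\item Near the boundary of weight space, the conditions at characters of order $p^n$ are interpolated by an analytic function that depends only on $n\bmod f$. One of these $f$ functions must vanish identically, so the condition holds on a component of the locus $k_\tau=1$.
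\item Algebraic functions on that locus cannot distinguish the classes of $n\bmod f$. We prove this with the symmetries of Fargues's Abel--Jacobi map \cite{Fa}, in the form used in \cite{BHHMS}.
\item All $f$ conditions therefore hold at one point of characteristic $p$, and together they kill $c$ there.
\end{enumerate}

It remains to see that a family which splits at $\p$ has CM. If $d$ is odd, or if there is a discrete series place, this follows from the work of Hida and Zhao in weight two \cite{Zh}. We include a proof in general. It follows the outline in \cite[\S7]{St}, using ideas of Bergdall \cite{Be}, Ding \cite{Di}, Buzzard--Taylor \cite{BT}, Kassaei \cite{Ka} and Hida \cite{Hi2}.

\subsection{Outline}

Section~\ref{s:fam} recalls facts about families and extracts the local condition. Section~\ref{s:loc} proves the local theorem. Section~\ref{s:con} constructs classical forms in a locally split family. Section~\ref{s:hec} uses their Hecke fields to obtain CM, and proves the main theorems. Section~\ref{s:end} records what is left open.

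\subsection{Notation}

We fix an isomorphism $\Qb_p\cong\C$ and normalize $\ord_p(p)=1$. The embeddings inducing $\q$ form $\Sigma_\q$. Class field theory is normalized so that the cyclotomic character is the norm on units. A character of $F_\q^\times$ that equals $\prod\sigma^{s_\sigma}$ near $1$ has \emph{$\sigma$-weight} $s_\sigma$. We write $D_{\rm rig}$ for the $(\varphi,\Gamma)$-module over the Robba ring, and $\RR(\delta)$ for the rank one module attached to $\delta$. Cocycles are continuous, and $\partial$ is the coboundary.

\section{Families of Hilbert modular forms}\label{s:fam}

\subsection{Nearly ordinary families}

We use the following standard facts.
\begin{enumerate}
\item[(H1)] The algebra $\HH$ is finite and torsion-free over $\Lambda$. It is generated by operators $a_\fl$ for $\fl\nmid\n p$ and by the values of characters $\chi_{1,\q},\chi_{2,\q}:F_\q^\times\to\HH^\times$ with product $\psi$. The ratio $\chi_\q=\chi_{1,\q}/\chi_{2,\q}$ is tautological on $U_\q$. Points of regular weight are classical \cite{Hi1}. Conversely, each nearly ordinary cuspidal eigenform with this tame level and determinant gives a point. In irregular weight one sees this by multiplying by lifts of powers of the Hasse invariant.
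\item[(H2)] A family carries an absolutely irreducible $\rho:G_F\to\GL_2(\operatorname{Frac}\I)$ with Frobenius traces $a_\fl$. Its restriction to $G_{F_\q}$ has subcharacter $\chi_{1,\q}$ and quotient $\chi_{2,\q}$ \cite{Hi1}.
\item[(H3)] The points of $\HH$, and all classical cuspidal eigenforms of finite slope, lie on the eigenvariety of \cite{AIP}. A point of weight $k$ is the eigensystem of an overconvergent cusp form of weight $k$. We record a point as a pair $(\rho,\delta)$, where the \emph{parameter} $\delta=(\delta_\q)$ consists of characters of the groups $F_\q^\times$, normalized so that $\delta_\q=\chi_{1,\q}$ on $\HH$. There is always a nonzero map $\RR(\delta_\q)\to D_{\rm rig}(\rho|_{G_{F_\q}})$, by density of regular classical points and \cite[\S6.3]{KPX}.
\end{enumerate}

A point $x$ of weight $k$ is \emph{generic at $\q$} if the smooth part of $\chi_{\q,x}$ is not $1$ or $|\cdot|^{\pm1}$. This holds if $\varepsilon_x$ is nontrivial on $U_\q$. If $x$ is also classical, its component at $\q$ is an irreducible principal series. The two refinements have parameters $\chi_{1,\q,x}$ and $\chi_{2,\q,x}\prod_{\sigma\in\Sigma_\q}\sigma^{k_\sigma-1}$.

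\subsection{Forms of partial weight one in families}\label{s:c}

Let $\tau\in\Sigma_\p$ and $K=F_\p$, viewed inside $\Qb_p$ through $\tau$. Let $\breve K$ be its completed maximal unramified extension. Let $E/K$ be finite and let $\eta:G_K\to E^\times$ have $\tau$-weight $0$. By Tate and Sen, $H^1(K,\C_p\otimes_KE(\eta))$ is a line over $E$, and $H^1(\breve K,\C_p\otimes_KE(\eta))$ is its base change to $\breve K\otimes_KE$.

We call a class in $H^1(K,E(\eta))$ \emph{$\tau$-trivial} if it maps to zero in this line. Equivalently, the associated extension has zero Sen operator at $\tau$. In a rigid analytic family this is a Zariski closed condition \cite{BC}.

Given a family, write $\rho|_{G_K}=\chi_{2,\p}\otimes\left(\begin{smallmatrix}\chi_\p&c\\0&1\end{smallmatrix}\right)$. Outside a proper closed subset, $\rho$ specializes in this basis to an irreducible representation. We multiply $c$ by a nonzero element of $\I$ so that it is $\I$-valued and vanishes on that subset.

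\begin{lemma}\label{sen}
If $x$ is classical and generic at $\p$, and $k_\tau=1$, then $c_x$ is $\tau$-trivial.
\end{lemma}
\begin{proof}
We use the second refinement, as in \cite{BP}. We may assume that $x$ is outside the closed subset. By (H3) there is a nonzero map to $D_{\rm rig}(\rho_x|_{G_K})$ from $\RR(\delta)$, where $\delta=\chi_{2,\p,x}\prod\sigma^{k_\sigma-1}$. By genericity there is no nonzero map from $\RR(\delta)$ to $\RR(\chi_{1,\p,x})$. Hence the extension splits after pullback along $\RR(\delta)\subset\RR(\chi_{2,\p,x})$. Since $k_\tau=1$, this inclusion is an isomorphism on the $\tau$-parts of the Sen modules.
\end{proof}

\section{Rigidity principles for local Galois cohomology}\label{s:loc}

In this section $K$ is unramified of degree $f$ over $\Q_p$, and $\tau$ is its inclusion in $\Qb_p$. Put $q=p^f$, $U_K=1+p\OO_K$ and $\kappa=p/(p-1)$.

\begin{theorem}\label{local}
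Let $V\cong\Z_p^d$ contain $U_K$, and let $\I\supset\OO_K[[V]]$ be a normal domain finite over $\OO_K[[V]]$. Let $\chi:G_K\to\I^\times$ be continuous and tautological on $U_K$, and let $c\in H^1(K,\I(\chi))$. Let $Z$ be a set of points $x$ at which $\chi_x$ has $\tau$-weight $0$ and $c_x$ is $\tau$-trivial. Then $c$ is torsion in each of the following cases, where $\varepsilon_x$ has finite order.
\begin{enumerate}
\item[(a)] $x|_V\equiv\varepsilon_x\bmod p$, and the $\varepsilon_x$ are Zariski dense in $\operatorname{Spec}\OO_K[[V]]$.
\item[(b)] $f=1$ and $Z$ is Zariski dense.
\item[(c)] $f=2$, $V=U_K$, and $x|_V=\varepsilon_x\sigma^{m_x}$, where $\sigma\neq\tau$ and the integers $m_x$ take infinitely many values.
\end{enumerate}
\end{theorem}

Galois cohomology is computed by a perfect complex compatible with base change. So a class that is nonzero at a point of $\operatorname{Spec}\I$ is nonzero on an open subset of the closure of that point. In case (b), Sen's theorem shows that $c_x$ vanishes on inertia, so $c_x=0$ whenever $\chi_x$ is ramified. This proves (b).

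\subsection{Choosing coordinates}

Limits over $Z$, and the words ``almost all'', will refer to an ultrafilter on $Z$.

\begin{lemma}\label{coords}
In case (a) there are an ultrafilter and independent $u_1,\dots,u_d\in V$, with $u_1,\dots,u_f$ a basis of $U_K$, such that the $T_i=[u_i]-1$ have the following properties. We have $\ord_pT_i(x)=\kappa p^{-n_i(x)}$ with integers $n_i(x)\to\infty$. Each difference $n_i-n_j$ with $i\ne j$ tends to $\pm\infty$, and $n_1-n_i\to+\infty$ for $2\le i\le f$.
\end{lemma}
\begin{proof}
Choose the ultrafilter so that $\varepsilon_x$ leaves every proper closed subset. Let $p^{n_u}$ be the order of $\varepsilon_x(u)$, so that $n_u\to\infty$ for $u\ne1$. Write $u\succ u'$ if $n_u-n_{u'}\to\infty$.

On any nonzero sublattice of $V$ we can write $\varepsilon_x=\zeta_x^{\lambda_x}$, with $\lambda_x$ a surjective linear form. Put $\lambda=\lim\lambda_x$. The elements outside $\ker\lambda$ dominate those inside it, and do not dominate each other. By induction, the classes of $\succ$ are the steps of a complete flag. Choose a basis $u_1\succ\dots\succ u_f$ of $U_K$, and let the other $u_i$ represent the remaining classes.
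\end{proof}

We will apply the following principle.
\begin{itemize}
\item[$(*)$] Let $t_1(x),\dots,t_s(x)$ have finite positive valuations, each ratio of two of which tends to $0$ or $\infty$. Then a power series in the $t_i$ with a fixed nonempty support and unit coefficients is nonzero at almost all $x$.
\end{itemize}
Indeed, the support has finitely many monomials that are minimal for divisibility, and one of them eventually has strictly least valuation. Applying $(*)$ to Teichm\"uller expansions in $p,T_1,\dots,T_d$ shows that $Z$ is Zariski dense in case (a). So we assume from now on that $f\ge2$.

Let $W$ be the rigid space over $K$ attached to $\Lambda_K=\OO_K[[U_K]]$, and let $W_\tau\subset W$ be the locus of $\tau$-weight $0$. Fix a basis $u_1,\dots,u_f$ of $U_K$, and let $(b_i)$ be the basis of $K$ that is trace-dual to $(\log u_i)$. Then $W_\tau$ is the smooth subgroup
\begin{equation}\label{Wtau}
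\textstyle\sum_i b_i\log y(u_i)=0 .
\end{equation}
It is geometrically connected. To see this, take $\sigma\ne\tau$. The locally $\sigma$-analytic characters form an open disc over $\C_p$ \cite{ST}, which lies in $W_\tau$ and contains all torsion points. The identity component of $W_\tau$ is $p$-divisible and contains a $p$-power of every point, so it is everything.

Put $T_i=[u_i]-1$ and $T=T_1$. On the inertia group $G=G_{\breve K}$ we have
\[
\chi=\omega\prod_{i\le f}(1+T_i)^{\lambda_i},
\]
where $\omega^{q-1}=1$ and the $\lambda_i:G\to\Z_p$ are the coordinates given by class field theory. In particular $\chi|_G$ takes values in $\Lambda_K$.

\subsection{A computation in the field of norms}

Let $H=\ker\lambda_1\subset G$. Choose $\gamma\in G$ with $\lambda_1(\gamma)=-1$, and put $\Delta=\gamma-1$. Give the tilt $\C_p^\flat$ the valuation $v(a)=\ord_p(a^\sharp)$. The field of norms of the $\Z_p$-extension cut out by $\lambda_1$ is $\Fb((X))$, where $\Fb=\Fb_p$ and $v(X)=1$. Its completed perfection is $\E=(\C_p^\flat)^H$ \cite{Wi}. Since $K$ is unramified and $p$ is odd, the upper ramification breaks are $1,2,3,\dots$. Hence
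\[
v(\gamma X/X-1)=1,\qquad v(\gamma^pX/X-1)=p+1 .
\]
Put $r_1=1-p^{-2}$ and $r_2=pr_1$, so that
\[
\frac{p+2}{p(p-1)}<r_1<\kappa<r_2<p .
\]
A series $\sum_{j\in\Z}a_jT^j$ \emph{converges at $r$} if $v(a_j)/r+j\to\infty$, and its valuation at $r$ is the minimum of these numbers. Let $\E\{T\}$ be the ring of series over $\E$ that converge at $r_1$ and $r_2$. With the smaller of the two valuations it is a Banach space over $\Fb((T))$.

\begin{lemma}\label{spectral}
The map $(b,a)\mapsto(\Delta-T)b+aX$ is an isomorphism of Banach spaces $\E\{T\}\oplus\Fb((T))\to\E\{T\}$. Moreover, $\Delta-T$ is injective on the series over $\E$ that converge at $r_2$.
\end{lemma}
\begin{proof}
Put $E_j=\Fb((X^{p^j}))$. The filtration $E_1\subset E_0\subset\E$ is stable under $\Delta$. As a filtration of valued spaces it is split by monomials, so we may treat the three graded pieces separately. Let $r\in[r_1,r_2]$.

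On $E_1$ the operator $\Delta$ raises valuations by at least $p>r$. So $\Delta-T$ is invertible on series over $E_1$.

We claim that on $E_0/E_1$ the operator $\Delta$ takes valuation $s$ to the next integer prime to $p$. Since $v(\Delta X^s)=s+1$ for $p\nmid s$, this is clear unless $s\equiv-1\bmod p$. In that case put $a=X^{s-p+2}$. In $E_0$ the elements $\Delta^{p-2}a$, $\Delta^{p-1}a$ and $\Delta^pa=(\gamma^p-1)a$ have valuations $s$, $s+1$ and $s+3$. Write $\Delta^{p-1}a=a_1+a_2$, where $a_1\in E_1$ and $a_2$ has exponents prime to $p$. Then $v(\Delta a_1)\ge s+1+p>s+3$, so $v(a_2)=s+2$. This proves the claim for $\Delta^{p-2}a$. Any other element of valuation $s$ in the quotient differs from a multiple of it by an element of valuation at least $s+2$, so the claim follows.

Thus the $\Delta^nX$, for $n\in\Z$, form an orthogonal basis of $E_0/E_1$, with valuations $\kappa n+O(1)$. Series over $E_0/E_1$ that converge at $r$ are therefore analytic functions of a variable $\Delta$ over $\Fb((T))$, on the circle $|\Delta|=|T|^{\kappa/r}$. On the circle $r=r_2$ the function $\Delta-T$ is a unit. On the annulus $r_1\le r\le r_2$ it is injective, with cokernel $\Fb((T))\cdot X$.

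Applying Frobenius, we see that $\Delta^p$ is bijective on $E_{-j}/E_{1-j}$ and raises valuations there by at most $(p+2)/p^j$. Solving one step at a time and passing to the completion shows that $\Delta^p$ is invertible on $\E/E_0$. Its inverse lowers valuations by at most $(p+2)/(p-1)<pr$. So $\Delta-T$ is invertible on series over $\E/E_0$. The open mapping theorem finishes the proof.
\end{proof}

\subsection{Interpolating the Sen operator}

Fix $N\ge1$. Let $B$ be the ring of series
\[
\sum[a_{i,j,\mu}]\,p^iT^jT_2^{\mu_2}\cdots T_f^{\mu_f}\qquad(a_{i,j,\mu}\in\C_p^\flat,\quad i,\mu_2,\dots,\mu_f\ge0,\quad j\in\Z)
\]
over the Witt vectors of $\C_p^\flat$ such that $v(a_{i,j,\mu})/r+j+N(i+|\mu|)\to\infty$ for $r=r_1,r_2$. The minimum of all these numbers is a submultiplicative valuation $v_B$, for which $B$ is complete. The group $G$ acts continuously by isometries.

Let $A\subset B$ be the subring where all $a_{i,j,\mu}\in\Fb$. Fix an integer $n_0$, and embed $\OO_K$ in the Witt vectors of $\Fb$ through the power $\varphi^{n_0}$ of Frobenius. This makes $A$ a $\Lambda_K$-algebra.

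\begin{proposition}\label{cyclic}
For $N$ large there are a cocycle $z_0:G\to B(\chi)$ and a constant $C$ such that every cocycle $z:G\to B(\chi)$ has the form $az_0+\partial b$, with $a\in A$, $b\in B$ and $v_B(a),v_B(b)\ge v_B(z)-C$.
\end{proposition}
\begin{proof}
The group $G$ acts on $X^{1/(q-1)}$ by a tame character of order $q-1$, up to principal units. Change the basis of $B(\chi)$ by $[X^{ep^M/(q-1)}]$, with suitable $e$ and large $M$. The action is then given by $\eta\cdot(1+T)^{\lambda_1}$, where $\eta$ is a multiplicative cocycle with $v_B(\eta-1)\ge N$.

Next we descend to $G/H$. As $\E$ is perfect, for open subgroups $H''\subset H'\subset H$ there is $\alpha\in(\C_p^\flat)^{H''}$ of relative trace $1$ with $v(\alpha)$ arbitrarily close to $0$. Dividing $[\alpha]$ by its trace gives such an element of $B$. So the successive approximation of Tate and Sen applies \cite[\S3.2]{BC}. It shows that an additive cocycle $H\to B$ is a coboundary, with a loss of at most $1$ in valuation. It also shows that $\eta|_H$ is the coboundary of some $m$ with $v_B(m-1)\ge N-1$.

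We may therefore assume that $\eta$ and $z$ are trivial on $H$, and that $v_B(\eta-1)\ge N-1$. Cocycles of $G/H\cong\Z_p$ correspond bijectively to their values at $\gamma$. Define $z_0$ by $z_0(\gamma)=[X]$, and put $D=\eta(\gamma)\gamma-(1+T)$. We must prove that
\begin{equation}\label{span}
B^H=D(B^H)+A\,[X],
\end{equation}
with bounded loss of valuation.

Let $x\in\E$. Lemma~\ref{spectral} gives
\[
\textstyle x=(\Delta-T)\sum x_jT^j+\bigl(\sum a_jT^j\bigr)X,
\]
with a loss $C_0$ that is independent of $N$. Replace every coefficient by its Teichm\"uller lift, and $\Delta-T$ by $D$. The errors come from $\eta(\gamma)-1$ and from the carries in Witt vector addition, which are divisible by $p$. They have valuation at least $v_B([x])-C_0+N-1$. Every element of $B^H$ is a sum of terms $[x]$ times a monomial of $A$, none of smaller valuation than the sum, and $D$ is $A$-linear. So for $N\ge C_0+2$ we obtain \eqref{span} by iteration.
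\end{proof}

Fix such an $N$. Call $y\in W_\tau(E)$ \emph{admissible} if, for some $n\equiv n_0\bmod f$,
\[
r_1<p^n\ord_pT(y)<r_2,\qquad N\ord_pT(y)<\min\bigl(1,\ord_pT_2(y),\dots,\ord_pT_f(y)\bigr).
\]
Then $[a]\mapsto(a^{1/p^n})^\sharp\otimes1$ and $T_i\mapsto1\otimes T_i(y)$ define a continuous $G$-equivariant map
\[
\theta_y:B\to\C_p\otimes_KE .
\]
The congruence on $n$ ensures that $\theta_y$ extends $y$ on $\Lambda_K$. The $E$-span of $\theta_y(B^H)$ is $\C_p^H\otimes_KE$. So \eqref{span} shows that $\theta_y(z_0)$ generates the free rank one $\breve K\otimes_KE$-module $H^1(G,\C_p\otimes_KE(\chi_y))$.

Now let $\I$ be finite over $\Lambda_0=\Lambda_K[[S]]$, where $S=(T_{f+1},\dots,T_d)$. Choose $e_j\in\I$ forming a basis over $\operatorname{Frac}\Lambda_0$. After clearing denominators we have $c|_G=\sum e_jc_j$, with cocycles $c_j:G\to\Lambda_0(\chi)$. Apply Proposition~\ref{cyclic} to the coefficient of each monomial in $S$. We get
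\begin{equation}\label{ell}
c_j=\ell_jz_0+\partial\beta_j,
\end{equation}
where $\ell_j\in A[[S]]$ and $\beta_j\in B[[S]]$ have bounded coefficients. Since $c_x$ comes from a class over $K$, its image over $\breve K$ is either zero or a generator. This gives the following criterion.

\begin{corollary}\label{crit}
Let $x$ be an $E$-point of $\I$ above $(y,s)$, with $y$ admissible. The element $\sum_je_j(x)\,\theta_y(\ell_j)(s)$ of $\breve K\otimes_KE$ is zero if $c_x$ is $\tau$-trivial, and is a unit otherwise.
\end{corollary}

\begin{proposition}\label{spread}
In cases (a) and (c), with suitable coordinates, every point $(y,s)$ of $\Lambda_0$ with $y\in W_\tau$ lies below a point $x$ at which $c_x$ is $\tau$-trivial.
\end{proposition}
\begin{proof}
Let $L\in A[[S]]$ be the value at $(\ell_j)$ of the norm form of $\I/\Lambda_0$ in the basis $(e_j)$. By Corollary~\ref{crit}, for admissible $y$ the conclusion holds at $(y,s)$ exactly when $\theta_y(L)(s)=0$. The set where the conclusion holds is the image of a closed analytic set under a finite map, so it is closed analytic. Admissibility is an open condition and $W_\tau$ is irreducible. It therefore suffices to show that admissible points exist and that $L=0$.

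In case (a), take the coordinates of Lemma~\ref{coords}, and choose $n_0\equiv n_1(x)\bmod f$ for almost all $x$. Almost all $x\in Z$ are then admissible, so $L$ vanishes at them. Up to a power of $T$, the series $L$ is a power series with Teichm\"uller coefficients in
\[
p/T^N,\quad T,\quad T_2/T^N,\dots,T_f/T^N,\quad T_{f+1},\dots,T_d .
\]
These quantities satisfy the hypothesis of $(*)$, so $L=0$.

In case (c), we may assume that the $m_x$ are distinct, and we take a nonprincipal ultrafilter. If the order of $\varepsilon_x$ stays bounded, infinitely many of our points lie in one affinoid of the curve $W_\tau$, and we conclude at once. Otherwise the proof of Lemma~\ref{coords} gives a basis with $n_{u_1}-n_{u_2}\to\infty$. If $n_{u_2}\to\infty$, we argue as in case (a).

In the remaining situation $\varepsilon_x(u_2)$ is almost always the same root of unity $\xi$. The values $T_2(x)=\xi\sigma(u_2)^{m_x}-1$ are distinct and converge to some $t\in K(\xi)$. Let $\varpi$ be a uniformizer of $K(\xi)$. Expanding $L$ in $\varpi/T^N$, $T$ and $(T_2-t)/T^N$, we again get $L=0$ from $(*)$.
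\end{proof}

\subsection{Algebraic functions on $W_\tau$}

The point above $y$ in Proposition~\ref{spread} might lie on different sheets of $\I$ for different classes $n_0$. The next result rules this out modulo $p$. Bounded functions on the one-dimensional character variety are studied in \cite{AB,BSS}; we only need algebraic ones.

We use the following rigidity theorem \cite{Ch,Ar}. Let $\OO_K^\times$ act on $U_K\cong p\OO_K$ by multiplication.
\begin{itemize}
\item[(R)] A prime ideal of $\Lambda_K/p$ that is stable under an open subgroup of $\OO_K^\times$ is zero or maximal.
\end{itemize}
Let $y_n\in W_\tau$ be the point where $T=\zeta_{p^n}-1$ and $T_2=\dots=T_f=0$.

\begin{proposition}\label{sym}
Let $g\in\OO(W_\tau)$ be integral over $\Lambda_K$. Then the images of $g(y_n)$ in $\OO_K[\zeta_{p^n}]/p=\F_q[T]/T^{(p-1)p^{n-1}}$ converge in $\F_q[[T]]$ as $n\to\infty$.
\end{proposition}
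\begin{proof}
We recall some facts about the period rings $B^+$ from \cite[Chapters 4 and 6]{FF}. For $x$ topologically nilpotent in a complete perfect $\F_q$-algebra, put $t(x)=\sum_{n\in\Z}[x^{q^{-n}}]p^n$. Then $\varphi^ft(x)=t(x^q)=p\,t(x)$, and $t$ is $\OO_K$-linear for the Lubin--Tate action. The map $(z_i)\mapsto\sum b_i\log[z_i]$ is a bijection from $f$-tuples of principal units onto $(B^+)^{\varphi^f=p^f}$. Over a perfectoid field, $x\ne0$ determines an untilt over $K$, in which $x$ generates the Lubin--Tate module. The zeros of $t(x)$ are the untilts determined by the $x^{q^j}$. Over $\C_p^\flat$, every element of $(B^+)^{\varphi^f=p^f}$ is a product of $f$ elements $t(x)$.

Let $R$ be the completed perfection of $\F_q[[X_1,\dots,X_f]]$. The equation
\[
\textstyle\sum_ib_i\log[z_i]=t(X_1)\cdots t(X_f)
\]
defines $z_i\in R$, and so a map $\Lambda_K/p\to R$ with $[u_i]\mapsto z_i$. Its image is fixed by the group $\mathfrak W$ generated by the permutations of the $X_i$ and the substitutions $X_i\mapsto X_i^{q^{j_i}}$ with $\sum j_i=0$.

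Untilt $R$ using $X_1$. We obtain the ring of functions bounded by $1$ on a perfectoid open polydisc over the completed Lubin--Tate tower. There $t(X_1)$ vanishes, so by \eqref{Wtau} the $z_i^\sharp$ define a map from this polydisc to $W_\tau$. Pull back $g$ and reduce modulo $p$. This gives $\Phi\in R/X_1^a$, for a fixed $a>0$. If $P$ is a monic polynomial over $\Lambda_K$ with $P(g)=0$, then $P(\Phi)=0$.

The stabilizer of $X_1$ in $\mathfrak W$ acts on the untilt and fixes the $z_i^\sharp$, so it fixes $\Phi$. Thus $w\Phi$, for $w\in\mathfrak W$, depends only on $wX_1=X_i^{q^j}$. Call it $\Phi_{i,j}\in R/X_i^{aq^j}$.

\emph{Claim: as $j\to\infty$, the $\Phi_{i,j}$ converge in $R$ to a limit independent of $i$.}

Let $i\ne i'$ and $|j-j'|\le1$. Let $w\in\mathfrak W$ be the reflection exchanging $X_i^{q^j}$ and $X_{i'}^{q^{j'}}$. Only finitely many $w$ occur. Let $R\to R_w$ be restriction to the fixed locus $X_i^{q^j}=X_{i'}^{q^{j'}}$.

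The map $\Lambda_K/p\to R_w$ is injective. Indeed, its kernel is prime, and is not maximal because the product of the $t(X_i)$ does not vanish on that locus. Letting $u\in\OO_K^\times$ act on both $X_i$ and $X_{i'}$ preserves the locus and multiplies the product by $u^2$. So the kernel is stable under the squares, and (R) applies.

Lift $\Phi_{i,j}$ to $\tilde\Phi\in R$ and put $\Psi=\tilde\Phi-w\tilde\Phi$. This lifts $\Phi_{i,j}-\Phi_{i',j'}$ and vanishes in $R_w$. Over $\Lambda_K/p$, write
\[
\operatorname{Res}_Y\bigl(P(Y),P(Y+Y')\bigr)=Y'^{\,e}Q(Y'),\qquad Q(0)\ne0 .
\]
Then $\Psi^eQ(\Psi)$ lies in the ideal generated by $P(\tilde\Phi)$ and $P(w\tilde\Phi)$. So its order of vanishing at the origin tends to infinity with $j$. The order of $Q(\Psi)$ is bounded, because its image in $R_w$ is the fixed nonzero element $Q(0)$. The order is a valuation on $R$, so $\Psi\to0$. Since $f\ge2$, the claim follows.

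Finally put $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)\in\C_p^\flat$, and factor $b_1\log[\epsilon]=\prod t(x_i)$. The point $(x_i)$ of $R$ has $(z_i)=(\epsilon,1,\dots,1)$. For \emph{every} $n$, the untilt $a\mapsto(a^{1/p^n})^\sharp$, with its induced $K$-structure, is a zero of $\log[\epsilon]$. It is therefore determined by some $x_i^{q^j}$, and $j\to\infty$ with $n$. In this untilt $(z_i^\sharp)$ is the point $y_n$. So the reduction of $g(y_n)$, evaluated at $T=\epsilon-1$, agrees with $\Phi_{i,j}(x_1,\dots,x_f)$ up to valuation $p^n$. The claim now gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{local}}

Suppose that $c$ is not torsion. Specialize $S$ to a point of $(p\OO_K)^{d-f}$ at which $c$ remains non-torsion on every component of the fibre. By Proposition~\ref{spread}, we may replace $\I$ by the normalization of one such component and assume the following. The ring $\I$ is finite over $\Lambda_K$, and $c$ is $\tau$-trivial on an irreducible closed analytic subspace $Y$ that surjects onto $W_\tau$.

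No nonzero element of $\I$ vanishes on $Y$, since $W_\tau$ contains all torsion points. So this property survives rescaling $c$ by $\operatorname{Frac}(\I)^\times$ and adding torsion classes. As $\I_{(p)}$ is a principal ideal domain, we can arrange that $c$ is nonzero at every generic point of $\I/p$. Choose the $e_j$ to be a basis of $\I_{(p)}$ over $\Lambda_{K,(p)}$, so that clearing denominators preserves this. There is then a nonzero $h\in\Lambda_K/p$ such that $c_z\ne0$ at every point $z$ of $\I/p$ with $h(z)\ne0$.

We may choose the basis $(u_i)$ so that $h(T,0,\dots,0)\ne0$. Indeed, the intersection over all bases of the ideals $(T_2,\dots,T_f)$ of $\Lambda_K/p$ is stable under $\OO_K^\times$, and so is zero by (R).

Let $\Lambda'$ be the integral closure of $\Lambda_K$ in $\OO(W_\tau)$. Proposition~\ref{sym} gives a homomorphism $y_\infty:\Lambda'\to\F_q[[T]]$. Extend it to the integral extension $\Lambda'\I\subset\OO(Y)$. We obtain a point $z$ of $\I$ with $h(z)\ne0$, with values in a finite extension $L$ of $\F_q((T))$. We will show that $c_z=0$.

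Let $P(Y_0,(Y_j))$ be the characteristic polynomial of $\sum e_jY_j$ for the covering $Y\to W_\tau$. It has coefficients in $\Lambda'$, and some degree $m$ in $Y_0$. Fix any $n_0$ and form the $\ell_j$ of \eqref{ell}. For large $n\equiv n_0\bmod f$ the point $y_n$ is admissible, so Corollary~\ref{crit} gives
\[
P_{y_n}\bigl(Y_0,(\theta_{y_n}(\ell_j))\bigr)=Y_0^m .
\]
Let a bar denote reduction modulo $(p,T_2,\dots,T_f)$. Undo the twist $\varphi^{n_0-n}$ on coefficients, which fixes $\OO_K$, and let $n\to\infty$. We get $P_{y_\infty}(Y_0,(\bar\ell_j))=Y_0^m$. Hence $\sum e_j(z)\bar\ell_j$ is nilpotent in the reduced ring $\Fb((T))\otimes_{\F_q((T))}L$, and so is zero. By \eqref{ell}, $c_z|_G$ is a coboundary in $\bar B\otimes_{\F_q((T))}L(\chi_z)$.

As $n_0$ varies we obtain all embeddings of $\F_q$ in $\bar B$. Therefore
\[
c_z|_G=\partial b\qquad\text{for some } b\in\bar B\otimes_{\F_p((T))}L(\chi_z).
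\]
Let $\varphi$ act on the coefficients in $\C_p^\flat$. Then $\varphi b$ converges at $pr_1=r_2$ and has the same coboundary, so $b-\varphi b$ is $G$-invariant. In a suitable basis, each of its coordinates is a series on which $G$ acts through $(1+T)^{-\lambda_1}$ times a character of order dividing $q-1$. The $(q-1)$-st power of such a series has coefficients in $\E$ and is killed by $\Delta-T'$, where $T'=(1+T)^{q-1}-1$. It vanishes by Lemma~\ref{spectral}, applied with the uniformizer $T'$.

Thus $b=\varphi b$, which means that $b\in L$. So $c_z$ vanishes on inertia. As $\chi_z$ is ramified, $c_z=0$. This contradiction proves the theorem. \qed

\section{Construction of classical forms}\label{s:con}

In this section $\I$ is a family such that $\rho|_{G_{F_\p}}$ splits. Let $\I^*$ be the eigensystem obtained by exchanging $\chi_{1,\p}$ and $\chi_{2,\p}$, and inverting the action of $U_\p$.

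\subsection{The companion family}

\begin{proposition}\label{comp}
The eigensystem $\I^*$ is a family.
\end{proposition}

Consider the quaternion algebra over $F$ that is split at all finite places and at $\nu\in\{0,1\}$ real places. Let $P\subset\Sigma$, and take a $p$-adic weight whose components $k_\sigma$ for $\sigma\in P$ are integers $\ge2$. Let $\mathcal A_P$ be the module of locally analytic functions on $\OO_F\otimes\Z_p$ that are locally polynomial of degree at most $k_\sigma-2$ in each variable $\sigma\in P$. Let $\mathcal E_P$ be the set of pairs $(\rho,\delta)$, with $\rho$ absolutely irreducible, that occur in the finite slope cohomology of $\mathcal A_P$ on the associated Shimura set or curve of tame level $\n$. We use these standard properties of overconvergent cohomology \cite{Ha,Di}.
\begin{enumerate}
\item[(E1)] By strong approximation, cohomology outside degree $\nu$ is Eisenstein. So cohomology localized at such a pair is exact in the coefficients, and is projective in families of weights. In particular $\mathcal E_P\subset\mathcal E_{P'}$ for $P'\subset P$.
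\item[(E2)] For fixed weights at $P$, membership in $\mathcal E_P$ is a Zariski closed condition in rigid families. The set $\mathcal E_\Sigma$ consists of the refined classical forms. The last assertion of (H3) holds on $\mathcal E_\emptyset$.
\item[(E3)] Let $\sigma\in\Sigma_\q\setminus P$, with $k_\sigma\ge2$ an integer. The $(k_\sigma-1)$-st derivative in the variable $\sigma$ is surjective on $\mathcal A_P$, with kernel $\mathcal A_{P\cup\{\sigma\}}$. It replaces $\delta_\q$ by $\delta_\q\sigma^{1-k_\sigma}$. The slope $\ord_p\delta_\q(p)$ is never negative. Hence a point of $\mathcal E_P$ of slope less than $k_\sigma-1$ lies in $\mathcal E_{P\cup\{\sigma\}}$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{comp}]
Choose a point of regular weight at which $\I$ is \'etale over $\Lambda$, the character $\varepsilon$ is nontrivial on each $U_\q$, and $\rho$ specializes to an irreducible representation split at $\p$. Let $Y$ be a small polydisc around it, with the weights $s_\sigma$ of the $\chi_\q$ as coordinates.

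Let $P\subset\Sigma_\p$, and let $y\in Y$ have positive even coordinates $s_\sigma$ for $\sigma\in P$. Let $\delta_P$ be the parameter equal to $\chi_{2,\p}\prod_{\sigma\in P}\sigma^{s_\sigma}$ at $\p$ and to $\chi_{1,\q}$ elsewhere. We show by descending induction on $P$ that $(\rho_y,\delta_P)\in\mathcal E_P$ for all such $y$. For $P=\Sigma_\p$ this holds at the classical points, by taking the second refinement at $\p$. It follows in general by (E2).

Assume it for $P$, and let $\sigma\in P$. By (E2) it suffices to treat $P\setminus\{\sigma\}$ at points $y$ whose coordinates are even integers, very negative on $\Sigma_\p\setminus P$ and positive elsewhere. The slope of $\delta_P$ is $\sum_Ps_\sigma$ at $\p$ and $0$ elsewhere, so $(\rho_y,\delta_P)$ is classical by (E3). We claim that $(\rho_y,\delta_{P\setminus\{\sigma\}})\in\mathcal E_{\Sigma\setminus\{\sigma\}}$, which is enough by (E1). The argument is that of \cite{Be,Di}.

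Suppose not. By (E3), the generalized eigenspace of $(\rho_y,\delta_P)$ for $\mathcal A_{\Sigma\setminus\{\sigma\}}$ is classical. Take the tame level to be the conductor, and fix a sign at infinity if $\nu=1$. This eigenspace is then one-dimensional. By (E1), the pair deforms over a disc on which only the $\sigma$-weight varies, as $s_\sigma+\epsilon$.

Let $D$ be the $(\varphi,\Gamma)$-module at $\p$ of this deformation, twisted by the inverse of its parameter. Every fibre of $D$ has nonzero $H^0$. By finiteness and base change \cite{KPX}, there is $e\in H^0(D)$ that is nonzero modulo $\epsilon$.

Work modulo $\epsilon^2$, in one factor of the $\sigma$-part of $D^+_{\rm dif}$. The residue of its connection $\nabla$ has eigenvalues $0$ and $-s_\sigma-\epsilon$. So the generalized kernel of $\nabla$ has a basis $e_1,e_2$, where $e_2$ spans its intersection with $tD_{\rm dif}^+$, and
\[
\nabla e_1=be_2,\qquad\nabla e_2=-\epsilon e_2 .
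\]
Since $\rho_y$ is de Rham, $b\in(\epsilon)$. By genericity, $e\bmod\epsilon$ is a multiple of the inclusion of $\RR(\delta_{P,\p})$ in the summand $\RR(\chi_{2,\p})$. This is divisible by $t$ at $\sigma$. So $e=a_1e_1+a_2e_2$, with $a_1\in(\epsilon)$ and $a_2$ a unit. Then $\nabla e=-\epsilon a_2e_2\ne0$, a contradiction.

Finally take $P=\emptyset$. By (E3), $\I^*$ is classical and nearly ordinary at the points of $Y$ whose coordinates are even integers, negative on $\Sigma_\p$ and positive elsewhere. These points are Zariski dense, so $\I^*$ factors through $\HH$.
\end{proof}

\subsection{Gluing}

\begin{proposition}\label{glue}
Let $x$ be a point of $\I$ of weight $k$, where $k_\sigma=1$ on $\Sigma_\p$ and $k_\sigma>d$ elsewhere. If $\rho_x$ is irreducible and $\varepsilon_x$ is nontrivial on every $U_\q$, then $x$ is classical.
\end{proposition}

We carry out the arguments of \cite{BT,Ka} at infinite level. Let $\mathcal X$ be the Hilbert modular variety over $\C_p$ with infinite level at $p$ and tame level $K_1(\n')$, for a sufficiently divisible $\n'$ prime to $p$. There is a $\GL_2(F\otimes\Q_p)$-equivariant period map
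\[
\pi:\mathcal X\to\Fl=(\PP^1)^\Sigma
\]
\cite{Sc,BHW}. Up to a twist of the action, $\omega^k$ is the pullback of $\boxtimes_\sigma\OO(k_\sigma)$, and we pull back the standard norm. We choose coordinates $z_\sigma$ so that the standard cusps lie above the point $\infty$ fixed by the upper triangular matrices.

For $Q\subset\Fl$ open, let $\mathcal M(Q)$ be the space of sections of $\omega^k$ on $\pi^{-1}(Q)$ that, locally on $Q$, are bounded and come from finite level. Then $\mathcal M(\Fl)$ consists of classical forms, and overconvergent forms give germs at $\infty$.

\begin{lemma}\label{ident}
A section of $\mathcal M$ on a connected open set is determined by its restriction to any nonempty open subset. A germ at $\infty$ with a given central character is determined by its $q$-expansion.
\end{lemma}
\begin{proof}
We may pull back to the moduli varieties that cover the components of $\mathcal X$, and use their minimal compactifications. Let $P$ be a translate of the closed unit polydisc, with coordinates $w$. The corresponding open polydiscs $P^\circ$ cover $\Fl$. By \cite{Sc}, $\pi^{-1}(P)$ comes from an affinoid at each deep enough level, and $w$ is a limit of tuples $w'$ of functions at finite level. The preimage of $P^\circ$ is stable under specialization in a proper variety, so it is partially proper. Hence $w'$ is proper over $P^\circ$. Being a map of affinoids, it is finite there.

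Let $Q'\subset Q\subset P^\circ$ be nonempty rational domains with $Q$ connected. Take $w'$ so close to $w$ that it defines the same preimages of $Q$ and $Q'$. Each connected component of $w'^{-1}(Q)$ is normal of dimension $d$. It therefore maps onto $Q$ and meets $w'^{-1}(Q')$. This proves the first assertion.

Now let $Q'$ shrink to $\infty$. By compactness, each such component contains a component of the part of the ordinary locus lying over $\infty$. The latter is finite and surjective over a component of the ordinary locus of level prime to $p$. So it contains a cusp over $\infty$ that is a translate of a standard cusp, necessarily by an upper triangular matrix. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{glue}]
By (H3) and Proposition~\ref{comp}, the point $x$ gives two overconvergent cusp forms $h$ and $h^*$ of weight $k$. Remove their Euler factors at $\n$. Their adelic $q$-expansions are then products of local Kirillov functions that differ only at $\p$.

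We extend $h$ over $\Fl$ one prime $\q$ at a time, keeping the domain in the other variables fixed. Write $K=F_\q$ and $g_{n,b}=\left(\begin{smallmatrix}p^n&b\\0&1\end{smallmatrix}\right)$.

\emph{Step 1: continuation.} The Kirillov function of $h$ at $\q$ is $v_0=\mu|\cdot|^{1/2}1_{\OO_K}$. It lies in the principal series $V$ attached to smooth characters $\mu,\mu'$ with ramified ratio. There are two models of $V$ as sections of a line bundle on $\PP^1(K)$, one for each ordering of the characters. Let $\operatorname{supp}$ denote support in the model where $v_0$ is the characteristic function of $\OO_K$, and $\operatorname{supp}'$ support in the other. Define $a$ by $\sum_{b\bmod p}g_{1,b}v_0=av_0$. The characteristic function of $b+p^n\OO_K$ is then $a^{-n}g_{n,b}v_0$.

For some $c\ge1$, the form $h$ is defined where $|z_\sigma|\ge|p|^{-c}$ for all $\sigma\in\Sigma_\q$. So $h_{n,b}=a^{-n}g_{n,b}h$ is defined on
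\[
\Omega_{n,b}=\{\,|z_\sigma-\sigma b|\ge|p|^{n-c}\text{ for all }\sigma\in\Sigma_\q\,\}.
\]
Let $v\in V$ have support in a compact open $D\subset K$. For large $n$ it is a combination of the $a^{-n}g_{n,b}v_0$ with $b\in D$. The corresponding combinations of the $h_{n,b}$ all have the same $q$-expansion. By Lemma~\ref{ident} they glue to a section $\alpha(v)$ on $\prod_\sigma(\PP^1\setminus\sigma D)$.

We have $\alpha(gv)=g\alpha(v)$ whenever $\infty\notin gD$. This is clear for upper triangular $g$. By subdividing $D$, the general case reduces to $v=g_{n,0}v_0$ with $n$ large and $g$ lower unipotent. Then $g$ fixes both $v$ and $g_{n,0}h$. So $\alpha(v)$ is defined, equivariantly, for every $v$ whose support is not all of $\PP^1(K)$.

\emph{Step 2: the prime $\p$.} In the same way $h^*$ gives a map $\alpha'$, adapted to $\operatorname{supp}'$. If $\operatorname{supp}v$ and $\operatorname{supp}'v$ miss a common point, then $\alpha(v)=\alpha'(v)$. Indeed, after moving that point to $\infty$, both have the $q$-expansion given by $v$.

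For a finite nonempty $S\subset\PP^1(K)$, every $v\in V$ is a sum $v_1+v_2$ with $\operatorname{supp}v_1$ and $\operatorname{supp}'v_2$ disjoint from $S$. To see this, we check that the evaluations at $S$ in the two models are linearly independent. Assume that $\infty\notin S$. On sections of the first model supported away from $S$, evaluation at $s$ in the second is the intertwining integral against $\eta(\,\cdot-s)$, for a ramified character $\eta$. These kernels are linearly independent, since only one of them is nonconstant near each $s$.

Given a point $(z_\sigma)$, choose $S$ to contain every $s$ such that $\sigma s=z_\sigma$ for some $\sigma$. Then $\alpha(v_1)+\alpha'(v_2)$ is defined near that point. By the first paragraph of this step, it does not depend on the decomposition, and hence not on $S$. These sections glue over $(\PP^1)^{\Sigma_\p}$. For $v=v_0$ they extend $h$.

\emph{Step 3: the primes $\q\ne\p$.} Let $\mathfrak s$ be the section of $\boxtimes_{\sigma\in\Sigma_\q}\OO(k_\sigma)$ that vanishes only along the divisors $z_\sigma=0$. Near ordinarity says that $h/\mathfrak s$ has a unit eigenvalue for $(N\q)^{-1}\sum_bg_{1,b}$ on the Igusa tower $\pi^{-1}(\infty)$. Therefore
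\[
|h_{n,b}|\le C\,|p|^{-n[K:\Q_p]}\prod_{\sigma\in\Sigma_\q}\min(1,|z_\sigma-\sigma b|)^{k_\sigma}\qquad\text{on }\Omega_{n,b}.
\]
As $k_\sigma>d$, this is $O(|p|^n)$ wherever $|z_\sigma-\sigma b|\le|p|^{n-c-1}$ for some $\sigma$.

Near a point $z$, add up those $h_{n,b}$, for $b\in\OO_K/p^n$, with $z\in\Omega_{n,b}$. By the estimate, these local sums glue to a section $H_n$ modulo sections of norm $O(|p|^n)$. On $\Omega_{n,b}$, the form $h_{n,b}$ is the sum of the $h_{n+1,b'}$ with $b'\equiv b\bmod p^n$. The other terms of $H_{n+1}$ are $O(|p|^n)$, so $H_{n+1}\equiv H_n$. The structure sheaf of a perfectoid space is $p$-adically complete, so the $H_n$ converge to a bounded section extending $h$.

The open subgroup generated by a deep principal congruence subgroup and the integral upper unipotent matrices fixes $h$. It permutes the $h_{n,b}$ for each $n$. So the limit comes from finite level.

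Thus $h$ is classical. It is cuspidal because $\rho_x$ is irreducible.
\end{proof}

\section{Bounded Hecke fields}\label{s:hec}

\subsection{Locally split families}

\begin{lemma}\label{count}
Fix a weight, a central character and a level away from $\p$. The number of such cuspidal representations that are nearly $\p$-ordinary, with given characters on $\OO_{F_\p}^\times$, is bounded independently of these characters.
\end{lemma}
\begin{proof}
In regular weight this is Hida's argument. The number is at most the dimension of the $U_\p$-ordinary part of the residual Betti cohomology at level $\Gamma_0(\p^n)$. This depends only on the reductions of the characters. It is independent of $n$, because a power of $U_\p$ lowers the level to $\Gamma_0(\p)$. In general, multiply by a lift of a power of the Hasse invariant. This embeds the reduction of the lattice of forms with integral $q$-expansion into that of a fixed regular weight, compatibly with $U_\p$.
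\end{proof}

\begin{proposition}\label{cm}
A family whose representation splits at a prime $\p\mid p$ has CM.
\end{proposition}

We quote two results.
\begin{enumerate}
\item[(M)] The zeros in $\mu_{p^\infty}^n$ of a power series over $\OO$ are the torsion points of a finite union of torsion translates of formal subtori \cite{Mo}.
\item[(Z)] Let a cover of $\mathbf G_m^n$ over a number field $L$ remain geometrically irreducible after pullback by every isogeny. Then its fibres over torsion points are irreducible over $L\Q^{\rm ab}$, outside a finite union of proper torsion cosets \cite[Theorem 2.1]{Za}.
\end{enumerate}

\begin{proof}
Choose a point of $\Lambda$ whose weight and character are as in Proposition~\ref{glue}. Twist it by the characters of $U_\p$ that factor through the norm to $1+p\Z_p$. We get a line with ring $\OO[[u-1]]$, where $u$ is the value of the twist at $1+p$. Let $\J$ be a component of $\I$ above this line. Such components are Zariski dense in $\I$, and only finitely many CM fields can occur at level $\n p^\infty$. So it suffices to find infinitely many CM points on $\J$.

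Let $m$ be an even integer and $\zeta\in\mu_{p^\infty}$ of large order. A point $x$ of $\J$ above $u=\zeta(1+p)^m$ is classical, of weight $|m|+1$ on $\Sigma_\p$. This follows from (H1) if $m>0$, from Proposition~\ref{comp} if $m<0$, and from Proposition~\ref{glue} if $m=0$. Let $\ell$ be the rational prime below $\fl$. By \cite{Sh} and the trivial bound,
\begin{equation}\label{size}
\ell^{C(|m|+1)}a_\fl(x)\text{ is integral, and all conjugates of }a_\fl(x)\text{ have size at most }2N\fl^{1/2},
\end{equation}
with $C$ independent of $\fl$, $m$ and $\zeta$. Similar bounds hold for $\alpha=\chi_{1,\p}(p)$.

\emph{Step 1: algebraic equations.} This step follows \cite{St}. Take $m=0$, and conjugate the form by an automorphism fixing the Galois closure of $F$, the values of $\psi$, and $\mu_{(N\p-1)p^\infty}$. The two $U_\p$-eigenvalues of the conjugate are $p$-integral, and their product is a unit. So the conjugate is nearly $\p$-ordinary. By Lemma~\ref{count}, the Hecke field has degree at most some $B$ over $\Q(\mu_{p^\infty})$.

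Let $a$ be $\alpha$ or one of the $a_\fl$. The minimal polynomial of $a(x)$ over $\Q(\mu_{p^\infty})$ has coefficients with bounded conjugates and bounded denominators. An element $\sum_{0\le j<p^{n-1}}\beta_j\zeta_{p^n}^j$, with $\beta_j\in\Z[\mu_p]$, has mean square over its conjugates equal to the sum of those of the $\beta_j$. Hence, for infinitely many $\zeta$, the number $a(x)$ is a root of
\[
Y^b+\textstyle\sum_ic_i\xi_iY^{n_i},
\]
where $n_i<b\le B$ and $c_i\in\Q(\mu_p)$ are fixed and only the $\xi_i\in\mu_{p^\infty}$ vary.

Substitute $Y=a$, take the norm from $\J$, and apply (M) in the variables $(u,\xi_i)$. The norm vanishes on a torsion translate of a one-parameter subgroup that dominates the $u$-line. So $a$ is integral of degree at most $B$ over the ring $\mathbb E$ of finite sums $\sum c_eu^e$, with $c_e\in\Qb_p$ and $e\in\Q_p$. Let $P_a\in\mathbb E[Y]$ be its minimal polynomial.

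\emph{Step 2: a common field.} Extend $e\mapsto(1+p)^e$ to a character $e\mapsto\varpi^e$ of $\Q_p$. Let $P_{a,m}$ be obtained from $P_a$ by $u^e\mapsto\varpi^{me}u^e$. For each continuous $\xi:\Q_p\to\mu_{p^\infty}$, the specialization $u^e\mapsto\xi(e)\varpi^{me}$ extends to a point $x(m,\xi)$ of $\J$. Then $a(x(m,\xi))$ is a root of $P_{a,m}(\xi,Y)$.

A nonzero element of $\mathbb E$ does not vanish at $\xi$ once $\xi(1)$ has large order. Hence two distinct monic irreducible polynomials over $\mathbb E$ have no common root at such $\xi$. Applying this to the conjugates of $P_{a,m}$ under $\operatorname{Aut}(\Qb_p/\Qb)$ shows that $P_{a,m}$ has algebraic coefficients.

In particular $\alpha(x(2,\xi))$ has bounded degree over $\Q(\mu_{p^\infty})$. Those conjugations in Step 1 that fix it preserve near $\p$-ordinarity. So by Lemma~\ref{count}, the Hecke fields are bounded for $m=2$ as well. Two automorphisms over $\Q(\mu_{p^\infty})$ that differ on $P_{a_\fl,m}$ also differ on $a_\fl(x(m,\xi))$, once $\xi(1)$ has large order. Therefore the coefficients of all the $P_{a_\fl,0}$ and $P_{a_\fl,2}$ lie in a single finite extension $L$ of $\Q(\mu_{p^\infty})$. Thus $\varpi^{2e}\in L$ for every exponent $e$ of every $P_{a_\fl}$.

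\emph{Step 3: counting exponents.} By (Z), all roots of $P_{a_\fl,m}(\xi,Y)$ are conjugate when $\xi(1)$ has large order. So they all satisfy \eqref{size}. Choose finitely many $\xi_j$ such that the matrix $(\xi_j(e))$, indexed by the exponents of $P_{a_\fl}$, is invertible. Evaluating at the characters $\xi\xi_j$ isolates each coefficient $c_e\varpi^{me}$. We find that its conjugates are bounded independently of $m$, and that its denominator divides $D_\fl\,\ell^{BC(|m|+1)}$ for some fixed $D_\fl$.

Let $m\to\pm\infty$. Then $\varpi^{2e}$ has absolute value $1$ at all places not above $\ell$, and $|\ord_v\varpi^{2e}|\le2BC\ord_v\ell$ at places $v\mid\ell$. By Kronecker's theorem these valuations determine $e$.

Now restrict to primes with $(N\fl)^{p-1}\not\equiv1\bmod p^2$. The number of places of $L$ above $\ell$ is then bounded, and so are their ramification indices. So $P_{a_\fl}$ has at most $M$ exponents, with $M$ independent of $\fl$.

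\emph{Step 4: conclusion.} Fix $r>(B+1)M$, and take $\xi$ with $\xi(1)$ of large order. Put $x_j=x(2,\xi^j)$ for $1\le j\le r$. For each $\fl$ as above, the numbers $Y_j=a_\fl(x_j)$ satisfy
\[
Y_j^b+\sum_{i\le M}\sum_{n<b}c_{i,n}z_i^jY_j^n=0\qquad(1\le j\le r)
\]
for some $b\le B$ and some $c_{i,n},z_i$. So they lie in a fixed subvariety of $\mathbf A^r$ of dimension at most $(B+1)M$. By Chebotarev, so does $(\operatorname{tr}\rho_{x_j}(g))_j$ for all $g$ in a nonempty open subset of $G_F$. Hence the Zariski closure of the joint image does not contain $\mathrm{SL}_2^r$.

If no $x_j$ had CM, each factor would contain $\mathrm{SL}_2$. Goursat's lemma would then make two of the $\rho_{x_j}$ twists of each other. This is impossible, because the characters $\chi_{\p,x_j}$ are distinct and have the same positive weights. So some $x_j$ has CM. Varying $\xi$ gives infinitely many CM points.
\end{proof}

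\begin{remark}
Steps 2--4 replace the argument sketched in \cite[\S6.1]{St}. That argument uses the assertion that $\ell$-Weil numbers of given weight and bounded degree over $\Q(\mu_{p^\infty})$ are finite in number up to roots of unity. In that form the assertion fails. The roots of $Y^2-(\zeta+\zeta^{-1})Y+\ell$ are Weil numbers all of whose conjugates have real part at most $1$. This is true of only finitely many multiples of a given one by roots of unity.
\end{remark}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{vary}]
Partition $Z$ according to a choice of $\tau$ with $k_\tau=1$, and keep a part that still satisfies the density hypothesis. Let $c$ be the class of Section~\ref{s:c}. By Proposition~\ref{cm} it suffices to show that $c$ is torsion.

In cases (i) and (ii) we may discard the points where $\varepsilon_x$ is trivial on $U_\p$. Lemma~\ref{sen} applies to the others. In case (i) we use Theorem~\ref{local}(a), noting that algebraic characters of $U$ are trivial modulo $p$. In case (ii) we use Theorem~\ref{local}(b).

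In case (iii) we may assume that $p$ is inert. If only finitely many weights occur, we are in case (i). Otherwise we use Theorem~\ref{local}(c). Here a point of weight $(k,1)$ with $k>3$ is generic, because the smooth part of $\chi_{\p,x}$ has valuation $1-k$ at $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If the classical points of weight $k$ are dense, then so are their characters $\varepsilon_x$, and Theorem~\ref{vary}(i) applies.

Conversely, let $\rho$ be induced from a character $\Psi$ of a CM field. Every $\q\mid p$ splits in that field, since $\chi_\q$ has infinite order. At a point $x$ of weight $k$, the character $\Psi_x$ is therefore locally algebraic and comes from a Hecke character. If $\rho_x$ is irreducible, its theta series is a cusp form of weight $k$ realizing $x$. Such points are dense.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Since $p$ is odd, twisting by characters of $p$-power conductor brings the determinants into a finite set. By (H1), the forms then lie on finitely many families. If one of these contains classical points of weight $(k,1)$ for infinitely many $k$, it splits at $p$ by Lemma~\ref{sen} and Theorem~\ref{local}(c). By Proposition~\ref{cm} it has CM, and so do all its members.
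\end{proof}

\section{Remaining cases}\label{s:end}

We have not treated $p=2$ or primes ramified in $F$. The proof of Lemma~\ref{spectral} depends on the exact ramification breaks.

For $d\ge3$ and $p$ not completely split, we do not prove Theorem~\ref{vary} without hypothesis (i). Weights of bounded conductor can be Zariski dense in $\operatorname{Spec}\Lambda$ while lying on an analytic curve, and our argument does not reach such a curve.

Finally, Theorem~\ref{main} gives non-density, not finiteness. The local theorem fails along special lines: for $f=2$, Rubin \cite{Ru} constructed non-torsion anticyclotomic classes that are de Rham at all characters whose conductor exponent has a given parity. Excluding infinitely many classical points on such a line will need a global argument.

\end{document}
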